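\documentclass[a4paper,12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\vN}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Approximation properties of noncommutative $L^p$ spaces]{On approximation properties of noncommutative $L^p$ spaces and Schatten classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Schatten class $S_p$ fails the uniform approximation property for every $p\neq2$. Szankowski obtained this in 1984 for $p>80$ and for $p<80/79$. We also construct a finitely generated exact sofic group whose noncommutative $L^p$ spaces fail Grothendieck's approximation property for every $p\neq2$. For the same group and every $1<p<\infty$, the inclusion of the reduced $L^p$ group algebra into the algebra of $p$-convoluters cannot be approximated by compact operators. The proofs extract a scalar symbol from a bounded map and follow its averages through a system of overlapping finite abelian subgroups.
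\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Classical $L^p$ spaces have strong approximation properties. Every finite-dimensional subspace is fixed pointwise by an operator of uniformly bounded norm whose rank is controlled by the dimension of the subspace \cite{PR}. This is called the uniform approximation property (UAP). It is natural to ask how much of it survives for the Schatten classes $S_p$ and for the $L^p$ spaces of von Neumann algebras.

After showing that $B(\ell^2)$ fails Grothendieck's approximation property (AP) \cite{Sz81}, Szankowski proved that $S_p$ fails the UAP when $p>80$ or $p<80/79$ \cite{Sz84}. By an ultrapower argument, there are noncommutative $L^p$ spaces without the AP in the same range \cite{JR}. To our knowledge, both problems have remained open for the other exponents $p\neq2$; see the discussions in \cite{PX,LdlS}.

More is known about approximation in the operator space sense. Junge and Ruan \cite{JR} showed that the Haagerup--Kraus approximation property \cite{HK} of a discrete group passes to its noncommutative $L^p$ spaces. Lafforgue and de la Salle \cite{LdlS}, and then de Laat and de la Salle \cite{dLdlS}, showed that the $L^p$ spaces of higher-rank lattices fail the operator space approximation property, in a range of exponents that exhausts $p\neq2$ as the rank grows. That failure is a weaker conclusion than failure of the AP.

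We settle both Banach space problems. For every $p\neq2$, the space $S_p$ fails the UAP (Theorem~\ref{thm:schatten}). More precisely, there are subspaces of dimension at most $k$ on which the identity cannot be extended to an operator of prescribed rank and of norm less than
\[
c_p\,k^{\frac14\left|\frac12-\frac1p\right|},
\]
however large the prescribed rank is. It follows that, for finite $p\neq2$, the space $L^p(M)$ has the UAP exactly when the von Neumann algebra $M$ is subhomogeneous (Corollary~\ref{cor:subhomogeneous}).

For the AP, we construct one finitely generated group $\Gamma$ that works for all exponents. Write $\vN\Gamma$ for its von Neumann algebra. For $1\leq q\leq p\leq\infty$, the inclusion
\[
L^p(\vN\Gamma)\longrightarrow L^q(\vN\Gamma)
\]
is a limit of compact operators, uniformly on compact sets, if and only if $q\leq2\leq p$ (Theorem~\ref{thm:Lp}). In particular, $L^p(\vN\Gamma)$ fails the AP for every $p\neq2$. The group $\Gamma$ is exact and sofic, and there are also finitely presented examples (Proposition~\ref{prop:properties} and Corollary~\ref{cor:examples}).

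Our argument shares an ingredient with Chung's treatment of the inclusion $F^p_\lambda(G)\to CV_p(G)$ of the reduced $L^p$ group algebra into the $p$-convoluters \cite[Lemma~6.1 and Theorem~6.2]{Chung}, which extends an argument of An, Lee and Ruan \cite{ALR}. To a map $T$ with values in the larger algebra, he attaches the function
\[
u_T(s)=\delta_s^*\bigl(T(\lambda_p(s))\delta_e\bigr).
\]
This function decays when $T$ has finite rank, and the coproduct shows that it is a multiplier when $T$ is $p$-completely bounded. Thus it is enough to study approximations of an inclusion. We use the same function for maps that are merely bounded. On a finite abelian subgroup the coproduct can be replaced by an average over characters, which needs no matrix norms (Lemma~\ref{lem:extraction}). We then build a group with enough finite abelian subgroups to prevent $u_T$ from decaying. In the setting of \cite{Chung}, this gives a convolver inclusion that is not approximable even as a map of Banach spaces (Theorem~\ref{thm:convolver}).

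Several ideas are borrowed. Telescoping a sequence of normalized traces goes back to Enflo \cite{Enflo}. Comparing consecutive traces through two pseudorandom subsets of a finite abelian group is Davie's method \cite{Davie}, and systems of overlapping partitions appear in Szankowski's work \cite{Sz78,Sz81}. Telescoping averages of multipliers, with estimates coming from bilinear forms over finite rings, is the approach of \cite{Laf,LdlS}. What we add is a realization of Davie's configuration by group elements. It uses a negatively curved complex of finite groups, and Agol's theorem \cite{Agol} supplies the finite models needed for $S_p$.

Section~2 fixes notation and states the results that we quote. Section~3 treats symbols of bounded maps, and Section~4 constructs the group. The AP for noncommutative $L^p$ spaces is studied in Section~5 and the UAP in Section~6. Section~7 returns to the convolver inclusion.

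\subsection*{AI Declaration}

This article was written by Claude, an AI system developed by Anthropic. Its arguments have not been independently verified by a human reader.

\section{Preliminaries}

Banach spaces are complex, and $p'$ is the conjugate exponent of $p\in[1,\infty]$. We write $S_p^d$ for the $d\times d$ matrices with the Schatten $p$-norm, and $S_\infty$ for the compact operators on $\ell^2$.

\subsection{Approximation properties of Banach spaces}

\begin{defn}
A bounded linear map $\theta:X\to Y$ is \emph{compactly approximable} if, for every compact set $K\subseteq X$ and every $\varepsilon>0$, there is a compact operator $T:X\to Y$ with $\|\theta x-Tx\|<\varepsilon$ for all $x\in K$.

A Banach space has the \emph{compact approximation property} if its identity map is compactly approximable. It has the \emph{AP} if the maps $T$ can be taken to have finite rank.
\end{defn}

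Composing a compactly approximable map with bounded maps on either side gives a compactly approximable map. Hence, if $\theta$ is not compactly approximable, then every Banach space through which $\theta$ factors fails the compact approximation property. Such a space fails the AP and has no Schauder basis.

\begin{defn} \cite{PR}
A Banach space $X$ has the \emph{UAP} if there are a constant $C$ and a function $r:\mathbb N\to\mathbb N$ with the following property. For every subspace $E\subseteq X$ of dimension at most $k$, there is an operator $T$ on $X$ with $T|_E=\mathrm{id}_E$, $\|T\|\leq C$ and $\operatorname{rank}T\leq r(k)$.
\end{defn}

\subsection{Function spaces on discrete groups}\label{sec:function}

Let $G$ be a discrete group.

\begin{defn}
A \emph{function space on $G$} is a Banach space $X$ with $\C G\subseteq X\subseteq c_0(G)$ such that $\|\delta_s\|_X=1$ and $|x(s)|\leq\|x\|_X$ for all $s\in G$ and $x\in X$.
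\end{defn}

For a function space $Y$ and $h\in\C G$, put $\langle y,h\rangle=\sum_sy(s)h(s)$, and let $\|h\|_{Y^*}$ be the norm of this functional on $Y$.

Let $\tau$ be the canonical trace on the group von Neumann algebra $\vN G$. For $p<\infty$, the space $L^p(\vN G)$ is the completion of $\vN G$ in the norm $\tau(|x|^p)^{1/p}$, and $L^\infty(\vN G)=\vN G$. We identify an element $x$ with its Fourier coefficients $x(s)=\tau(\lambda_s^*x)$. Then $C_r^*(G)$ and all the $L^p(\vN G)$ are function spaces, and there are contractive inclusions
\[
C^*_r(G)\subseteq L^p(\vN G)\subseteq L^q(\vN G)\qquad(q\leq p).
\]
Also $L^2(\vN G)=\ell^2(G)$. For real-valued $h\in\C G$, H\"older's inequality gives
\begin{equation}\label{eq:holder}
\|h\|_{L^q(\vN G)^*}\leq\|h\|_{L^{q'}(\vN G)}.
\end{equation}
If $g$ is supported on a finite abelian subgroup $B$ and $\widehat g(\chi)=\sum_sg(s)\chi(s)$, then
\begin{equation}\label{eq:abelian}
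\|g\|_{L^p(\vN G)}=\Bigl(\frac1{|B|}\sum_{\chi\in\widehat B}|\widehat g(\chi)|^p\Bigr)^{1/p},
\end{equation}
with the maximum when $p=\infty$. Multiplying $g$ by a character of $B$ does not change this norm.

\subsection{Complexes of groups and cube complexes}

We use three results from geometric group theory. The terminology of the first is that of \cite[Chapter~II.12]{BH}.

\begin{thm} \cite[Theorems~II.12.28 and~III.$\mathcal C$.4.17]{BH} \label{thm:developable}
Let $Z$ be a simply connected two-dimensional simplicial complex made of copies of one hyperbolic triangle, and consider a simple complex of groups over $Z$. Suppose that, in the local development at each vertex, every embedded loop in the link has length at least $2\pi$. Then the local groups inject into their direct limit $G$. The development is a $\mathrm{CAT}(-1)$ complex on which $G$ acts with strict fundamental domain $Z$ and with the local groups as stabilizers.
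\end{thm}

\begin{thm} \cite[Theorem~1.1]{Agol}, \cite{HW} \label{thm:agol}
A word-hyperbolic group that acts properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex is virtually special, and therefore residually finite.
\end{thm}

\begin{thm} \cite{BCGNW} \label{thm:exact}
A countable group acting on a finite-dimensional $\mathrm{CAT}(0)$ cube complex is exact if all vertex stabilizers are exact.
\end{thm}

\section{Symbols of bounded maps and finite abelian subgroups}

In this section, we extract a function on the group from a bounded map. We then describe the finite configuration on which this function will be tested.

\subsection{Extraction of the symbol}

For function spaces $X$ and $Y$ on $G$ and a bounded map $T:X\to Y$, define the \emph{symbol} of $T$ by
\[
u_T(s)=(T\delta_s)(s)\qquad(s\in G).
\]
If $X\subseteq Y$, then the inclusion is bounded by the closed graph theorem, and its symbol is the constant function $1$.

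For $g$ supported on a specified finite abelian subgroup $B$, write
\[
[g]_X=\max_{\chi\in\widehat B}\|\chi g\|_X,\qquad
[g]_{Y^*}=\max_{\chi\in\widehat B}\|\chi g\|_{Y^*}.
\]

\begin{lem} (cf.\ \cite[Lemma~6.1]{Chung}) \label{lem:extraction}
Let $T:X\to Y$ be a bounded map between function spaces on $G$.
\begin{enumerate}
\item[(i)] If $g$ and $h$ are supported on a finite abelian subgroup $B$, then
\[
\Bigl|\sum_{s\in B}g(s)h(s)u_T(s)\Bigr|\leq[h]_{Y^*}\max_{\chi\in\widehat B}\|T(\chi g)\|_Y.
\]
\item[(ii)] If $T$ is compact, then $u_T\in c_0(G)$.
\item[(iii)] If $X=Y=L^p(\vN G)$ and $T$ has rank at most $r$, then $\|u_T\|_{\ell^2(G)}\leq r\|T\|$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Orthogonality of characters gives
\begin{align*}
\frac1{|B|}\sum_{\chi\in\widehat B}\langle T(\chi g),\overline\chi h\rangle
&=\sum_{s,t\in B}g(s)h(t)(T\delta_s)(t)\,\frac1{|B|}\sum_{\chi\in\widehat B}\chi(s)\overline{\chi(t)}\\
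&=\sum_{s\in B}g(s)h(s)u_T(s).
\end{align*}
The estimate follows by bounding each term on the left.

(ii) The set $\{T\delta_s:s\in G\}$ is relatively compact in $Y$, and hence in $c_0(G)$. Its members therefore tend to zero at infinity uniformly.

(iii) Using an Auerbach basis of the range, write $T$ as a sum of at most $r$ maps $x\mapsto\omega(x)b$ with $\|b\|\leq1$ and $\|\omega\|\leq\|T\|$. The symbol of such a map is $s\mapsto\omega(\delta_s)b(s)$. If $p\geq2$, then $\|b\|_{\ell^2}\leq1$ and $|\omega(\delta_s)|\leq\|T\|$. If $p\leq2$, then $|b(s)|\leq1$, and $\omega$ restricts to a functional of norm at most $\|T\|$ on $\ell^2(G)$. In both cases the symbol has $\ell^2$ norm at most $\|T\|$.
\end{proof}

\subsection{Two pseudorandom subsets of an affine hyperplane}

Let $j\geq1$ and put $a=16^j$. Consider the elementary abelian $2$-group
\[
B=\F_4^j\times\F_4^j\times\F_4\times\F_2
\]
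and its subsets
\begin{align*}
H&=\{(x,y,z,t)\in B:t=1\},\\
H^-&=\{(x,y,z,1):z=x\cdot y\},\\
H^+&=\{(x,y,z,1):z-x\cdot y\notin\F_2\}.
\end{align*}
The sets $H^-$ and $H^+$ are disjoint, and
\[
|H^-|=a,\qquad|H^+|=2a,\qquad|H|=4a.
\]
Let $\mu^\pm$ be the uniform probability measure on $H^\pm$, and put $f=\mu^+-\mu^-$. We call these data the \emph{block of size $a$}. All characters of $B$ are real-valued.

\begin{lem} \label{lem:block}
The set $H^-$ generates $B$, and $|\widehat f(\chi)|\leq2a^{-1/2}$ for every $\chi\in\widehat B$.
\end{lem}

\begin{proof}
Fix a nontrivial additive character $\psi$ of $\F_4$. Every character of $B$ has the form
\[
\chi(x,y,z,t)=\psi(\xi\cdot x+\eta\cdot y+\zeta z)\,\sigma^t,
\]
where $\xi,\eta\in\F_4^j$, $\zeta\in\F_4$ and $\sigma=\pm1$. For $c\in\F_4$, let $\mu^c$ be uniform on $\{(x,y,x\cdot y+c,1)\}$. Then
\[
\widehat{\mu^c}(\chi)=\sigma\,\psi(\zeta c)\,16^{-j}\sum_{x,y}\psi\bigl(\xi\cdot x+(\eta+\zeta x)\cdot y\bigr).
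\]
If $\zeta=0$, this does not depend on $c$. If $\zeta\neq0$, the sum over $y$ vanishes for all but one $x$, so $|\widehat{\mu^c}(\chi)|=4^{-j}=a^{-1/2}$. Since $\mu^-=\mu^0$ and $\mu^+$ is the average of two of the measures $\mu^c$, the estimate follows.

If $\chi$ is trivial on $H^-$, then $\widehat{\mu^0}(\chi)=1$. This forces $\zeta=0$, then $\xi=\eta=0$, and finally $\sigma=1$. Hence $H^-$ generates $B$.
\end{proof}

\begin{lem} \label{lem:Lp-norms}
Suppose that $B$ is a subgroup of $G$. For $1\leq p\leq\infty$,
\[
[f]_{L^p(\vN G)}\leq2a^{-1/2},\qquad[\one_H]_{L^p(\vN G)}=(4a)^{1-1/p}.
\]
\end{lem}

\begin{proof}
The first estimate follows from \eqref{eq:abelian} and Lemma~\ref{lem:block}. Since $H$ is a coset of a subgroup of index two, $|\widehat{\one_H}|$ equals $|H|$ at two of the $2|H|$ characters and vanishes at the others. Now apply \eqref{eq:abelian} again.
\end{proof}

\section{A group generated by overlapping abelian subgroups}

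We now arrange blocks in levels, so that each element of $H^+$ in a block of one level is an element of $H^-$ in a block of the next. For $n\geq1$, put
\[
a_n=16^{\lceil n/16\rceil}.
\]
This sequence is nondecreasing and satisfies
\begin{equation}\label{eq:growth}
a_n\geq2^{n/4},\qquad a_{n+1}^4\leq2^{n+16}.
\end{equation}

\subsection{The incidence graph}

\begin{lem} \label{lem:graph}
There is a simple graph $\Lambda$ with vertex set $\bigsqcup_{n\geq1}V_n$ such that:
\begin{enumerate}
\item[(i)] $|V_n|=2^{n+20}/a_n$, and every edge joins two consecutive levels;
\item[(ii)] each $v\in V_n$ has $2a_n$ neighbours in $V_{n+1}$ and, if $n\geq2$, has $a_n$ neighbours in $V_{n-1}$;
\item[(iii)] every cycle has length at least $6$.
\end{enumerate}
\end{lem}

\begin{proof}
A graph satisfying (i) is bipartite, so for (iii) it suffices to avoid cycles of length $4$. Start with a set $V_1$ of the required size. Suppose that the graph has been built up to level $n$, and put $a=a_{n+1}$. By \eqref{eq:growth}, $|V_n|$ is a power of two and is at least $16a^3$. In particular, it is divisible by $a$.

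We add $V_{n+1}$ in $2a_n$ rounds. In each round, we partition $V_n$ into classes of size $a$ and add, for each class, a new vertex joined to its members.

At the start of a round, say that two distinct vertices of $V_n$ \emph{conflict} if they have a common neighbour. A vertex of $V_n$ has at most $3a$ neighbours, and each of these has at most $2a$ neighbours in $V_n$. So each vertex conflicts with at most $6a^2$ others.

Choose a partition that minimizes the number of conflicting pairs lying in a common class. Suppose that $u$ conflicts with another member of its class $P$. At most $6a^3$ vertices conflict with a member of $P$. At most $6a^3$ vertices lie in a class containing a vertex that conflicts with $u$, and these include the members of $P$. Since $|V_n|>12a^3$, some vertex $w\in V_n$ is of neither kind. Exchanging $u$ and $w$ lowers the number of conflicting pairs within classes, a contradiction. Thus no class contains a conflicting pair.

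A new cycle of length $4$ would pass through a new vertex, two members of its class, and a second common neighbour of those two members. This neighbour cannot be old, because the members do not conflict. It cannot be new, because each vertex of $V_n$ gains exactly one neighbour in the round. Hence no such cycle is created.

After the last round, (ii) holds and $|V_{n+1}|=2a_n|V_n|/a=2^{n+21}/a_{n+1}$.
\end{proof}

\subsection{The group and its finite models}

For each $v\in V_n$, take a copy $(B_v,H_v,H_v^\pm,\mu_v^\pm,f_v)$ of the block of size $a_n$. Choose a bijection $\epsilon\mapsto s_{v,\epsilon}$ from the edges joining $v$ to $V_{n+1}$ onto $H_v^+$. If $n\geq2$, choose also a bijection $\epsilon\mapsto s_{v,\epsilon}$ from the edges joining $v$ to $V_{n-1}$ onto $H_v^-$.

For $2\leq N\leq\infty$, let $\Lambda_N$ be the subgraph spanned by the levels $V_n$ with $n\leq N$. Let $\Gamma_N$ be the quotient of the free product of the groups $B_v$, $v\in\Lambda_N$, by the relations
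\[
s_{v,\epsilon}=s_{w,\epsilon}\qquad\text{for each edge $\epsilon=\{v,w\}$ of $\Lambda_N$}.
\]
Put $\Gamma=\Gamma_\infty$. This group is the direct limit of the groups $\Gamma_N$ with $N<\infty$.

\begin{prop} \label{prop:development}
For $2\leq N\leq\infty$, the groups $B_v$, $v\in\Lambda_N$, inject into $\Gamma_N$, and $\Gamma_N$ acts on a $\mathrm{CAT}(0)$ square complex with finite vertex stabilizers. If $N<\infty$, then $\Gamma_N$ is word-hyperbolic and residually finite.
\end{prop}

\begin{proof}
Let $Z$ be the cone, with apex $o$, over the barycentric subdivision of $\Lambda_N$. It is contractible, and its triangles are the triples $(o,\epsilon,v)$ in which $v$ is an endpoint of the edge $\epsilon$. Assign the trivial group to $o$, a group of order two to each $\epsilon$, and $B_v$ to each $v$. Send the generator at $\epsilon$ to $s_{v,\epsilon}\in B_v$. This defines a simple complex of groups over $Z$ with direct limit $\Gamma_N$.

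Make each triangle hyperbolic, with angles $\pi/6$ at $o$, $\pi/2$ at $\epsilon$ and $\pi/4$ at $v$. This is possible because the sum of these angles is less than $\pi$. The links in the local developments are as follows.
\begin{enumerate}
\item[(a)] At $o$, the link is the barycentric subdivision of $\Lambda_N$. By Lemma~\ref{lem:graph}, an embedded loop has at least $12$ edges, each of length $\pi/6$.
\item[(b)] At $\epsilon$, the link is a cycle with four edges, each of length $\pi/2$.
\item[(c)] At $v$, the link is the barycentric subdivision of the graph with vertex set $B_v$ whose edges are the cosets $\{b,bs_{v,\epsilon}\}$. This graph is simple, since the $s_{v,\epsilon}$ are distinct involutions. It is bipartite, since they all have last coordinate $1$. So an embedded loop in the link has at least $8$ edges, each of length $\pi/4$.
\end{enumerate}
Thus Theorem~\ref{thm:developable} applies. The groups $B_v$ inject into $\Gamma_N$, and the development $D$ is $\mathrm{CAT}(-1)$.

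Each triangle of $D$ has exactly one vertex of edge type, and the four triangles around such a vertex form a quadrilateral. These quadrilaterals give $D$ the structure of a square complex, which is preserved by $\Gamma_N$. Its vertex links are $\Lambda_N$ and the graphs in (c) before subdivision. They are simple and have no triangles. As $D$ is simply connected, Gromov's link condition shows that $D$ is $\mathrm{CAT}(0)$ when the squares are given the Euclidean metric. Its vertex stabilizers are trivial or conjugate to some $B_v$.

If $N<\infty$, then $Z$ is finite, so $D$ is locally finite and the action is proper and cocompact. The $\mathrm{CAT}(-1)$ metric shows that $\Gamma_N$ is word-hyperbolic. Theorem~\ref{thm:agol}, applied to the square structure, shows that it is residually finite.
\end{proof}

\begin{defn}
An \emph{$N$-model} is a discrete group $G$ together with a homomorphism $\Gamma_N\to G$ that is injective on $B_v$ for every $v\in\Lambda_N$.
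\end{defn}

In an $N$-model, we regard the groups $B_v$ as subgroups of $G$.

\begin{cor} \label{cor:models}
Every discrete group containing $\Gamma$ is an $\infty$-model. For every finite $N\geq2$, there is a finite $N$-model.
\end{cor}

\begin{proof}
The first assertion is contained in Proposition~\ref{prop:development}. For the second, take a finite quotient of $\Gamma_N$ in which the finitely many nontrivial elements of the groups $B_v$ survive.
\end{proof}

\begin{prop} \label{prop:properties}
The group $\Gamma$ is finitely generated, exact, and locally embeddable into finite groups. In particular, it is sofic.
\end{prop}

\begin{proof}
If $v\in V_{n+1}$, then every element of $H_v^-$ belongs to some $B_w$ with $w\in V_n$. By Lemma~\ref{lem:block} and induction, $\Gamma$ is generated by the groups $B_v$ with $v\in V_1$. Exactness follows from Proposition~\ref{prop:development} and Theorem~\ref{thm:exact}.

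Let $F\subseteq\Gamma$ be finite. For large finite $N$, we can lift $F$ to $\Gamma_N$ so that every relation $st=u$ among elements of $F$ still holds. The lifts are distinct, and they remain distinct in some finite quotient of $\Gamma_N$.
\end{proof}

\section{The approximation property for noncommutative $L^p$ spaces}

In this section, we compare the averages of a symbol over consecutive levels. This gives a criterion for an inclusion of function spaces to fail compact approximability, which we apply to the spaces $L^p(\vN G)$.

\subsection{Averages of the symbol}

Let $G$ be an $N$-model. For finite $n\leq N$, define a probability measure on $G$ by
\[
\nu_n=\frac1{|V_n|}\sum_{v\in V_n}\mu_v^-.
\]

\begin{lem} \label{lem:measures}
We have
\[
|\supp\nu_n|\leq2^{n+20},\qquad\|\nu_n\|_{\ell^\infty}\leq a_n^{-1},\qquad\|\nu_n\|_{\ell^2}\leq a_n^{-1/2}.
\]
Moreover, for $n<N$,
\[
\nu_{n+1}-\nu_n=\frac1{|V_n|}\sum_{v\in V_n}f_v.
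\]
\end{lem}

\begin{proof}
Each $\mu_v^-$ is uniform on $a_n$ distinct elements of $G$, and $|V_n|a_n=2^{n+20}$. This gives the three estimates.

Choose an edge $\epsilon=\{v,w\}$ with $v\in V_n$ and $w\in V_{n+1}$ uniformly at random, and consider the element $s_{v,\epsilon}=s_{w,\epsilon}$ of $G$. Conditioning on $w$ shows that its distribution is $\nu_{n+1}$. Conditioning on $v$ shows that its distribution is $|V_n|^{-1}\sum_v\mu_v^+$. Subtracting $\nu_n$ gives the identity.
\end{proof}

Let $X\subseteq Y$ be function spaces on $G$. For a bounded map $T:X\to Y$, put
\[
\beta_n(T)=\sum_{s\in G}\nu_n(s)u_T(s).
\]
For $n<N$, put
\[
\varepsilon_n(X,Y)=\max_{v\in V_n}\min\bigl\{[f_v]_X[\one_{H_v}]_{Y^*},\ [\one_{H_v}]_X[f_v]_{Y^*}\bigr\},
\]
where the brackets refer to the subgroup $B_v$. Let $(g_v,h_v)$ be whichever of the pairs $(f_v,\one_{H_v})$ and $(\one_{H_v},f_v)$ attains the minimum. In either case, the pointwise product $g_vh_v$ equals $f_v$. Lemmas~\ref{lem:extraction}(i) and~\ref{lem:measures} therefore give
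\begin{equation}\label{eq:step}
|\beta_{n+1}(T)-\beta_n(T)|\leq\varepsilon_n(X,Y)\max_{v\in V_n,\ \chi\in\widehat{B_v}}\frac{\|T(\chi g_v)\|_Y}{[g_v]_X}\leq\varepsilon_n(X,Y)\|T\|.
\end{equation}

\begin{prop} (cf.\ \cite{Enflo,Davie}) \label{prop:criterion}
Let $X\subseteq Y$ be function spaces on an $\infty$-model. If $\sum_n\varepsilon_n(X,Y)<\infty$, then the inclusion $\iota:X\to Y$ is not compactly approximable.
\end{prop}

\begin{proof}
Choose positive numbers $t_n\to0$ such that
\[
C=1+\sum_n\frac{\varepsilon_n(X,Y)}{t_n}<\infty.
\]
Let $K\subseteq X$ consist of $0$, the vectors $\delta_s$ with $s\in\supp\nu_1$, and the vectors
\[
\frac{t_n\,\chi g_v}{[g_v]_X}\qquad(n\geq1,\ v\in V_n,\ \chi\in\widehat{B_v}).
\]
Each level contributes finitely many vectors of norm at most $t_n$, so $K$ is compact.

For any bounded map $R:X\to Y$, we have $|\beta_1(R)|\leq\sup_{x\in K}\|Rx\|$. Summing the first inequality in \eqref{eq:step} then gives
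\[
|\beta_n(R)|\leq C\sup_{x\in K}\|Rx\|\qquad(n\geq1).
\]
Now let $T:X\to Y$ be compact. Then $u_T\in c_0(G)$ by Lemma~\ref{lem:extraction}(ii). Since the $\nu_n$ are probability measures with $\|\nu_n\|_{\ell^\infty}\to0$, we get $\beta_n(T)\to0$. On the other hand, $\beta_n(\iota)=1$ for all $n$. Taking $R=\iota-T$ and letting $n\to\infty$, we obtain
\[
\sup_{x\in K}\|x-Tx\|_Y\geq1/C. \qedhere
\]
\end{proof}

\subsection{Inclusions of noncommutative $L^p$ spaces}

\begin{lem} \label{lem:epsilon}
Let $G$ be an $N$-model, let $n<N$, and write $L^p=L^p(\vN G)$.
\begin{enumerate}
\item[(i)] If $q\geq2$ and $X$ is $C_r^*(G)$ or $L^q$, then $\varepsilon_n(X,L^q)\leq4a_n^{1/q-1/2}$.
\item[(ii)] If $p\leq2$ and $Y$ is $L^p$ or $L^1$, then $\varepsilon_n(L^p,Y)\leq4a_n^{1/2-1/p}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $v\in V_n$. By \eqref{eq:holder} and Lemma~\ref{lem:Lp-norms}, in case (i) we have
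\[
[f_v]_X[\one_{H_v}]_{(L^q)^*}\leq2a_n^{-1/2}(4a_n)^{1/q},
\]
and in case (ii) we have
\[
[\one_{H_v}]_{L^p}[f_v]_{Y^*}\leq(4a_n)^{1-1/p}\,2a_n^{-1/2}.
\]
In both estimates the exponent of $4$ is at most $1/2$.
\end{proof}

\begin{thm} \label{thm:Lp}
Let $G$ be a discrete group containing $\Gamma$, and let $1\leq q\leq p\leq\infty$. The following are equivalent:
\begin{enumerate}
\item[(i)] The inclusion $L^p(\vN G)\to L^q(\vN G)$ is compactly approximable.
\item[(ii)] $q\leq2\leq p$.
\end{enumerate}
In particular, for every $p\neq2$, the space $L^p(\vN G)$ fails the compact approximation property, and hence the AP.
\end{thm}

\begin{proof}
If (ii) holds, then the inclusion factors through the Hilbert space $L^2(\vN G)$, which has the AP. This gives (i).

Suppose that $q>2$. By \eqref{eq:growth} and Lemma~\ref{lem:epsilon}(i), the numbers $\varepsilon_n(C_r^*(G),L^q(\vN G))$ are summable. By Proposition~\ref{prop:criterion}, the inclusion $C^*_r(G)\to L^q(\vN G)$ is not compactly approximable. It factors through the map in (i), so (i) fails.

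Suppose that $p<2$. In the same way, Lemma~\ref{lem:epsilon}(ii) shows that the inclusion $L^p(\vN G)\to L^1(\vN G)$ is not compactly approximable. It too factors through the map in (i).
\end{proof}

\begin{cor} \label{cor:examples}
For each of the following finite von Neumann algebras $M$, the space $L^p(M)$ fails the AP for every $p\neq2$:
\begin{enumerate}
\item[(i)] the $\mathrm{II}_1$ factor $\vN(\Gamma*\mathbb Z)$, which has separable predual;
\item[(ii)] the von Neumann algebra of a certain finitely presented group;
\item[(iii)] the tracial ultrapower $\mathcal R^\omega$ of the hyperfinite $\mathrm{II}_1$ factor, for any free ultrafilter $\omega$ on $\mathbb N$.
\end{enumerate}
\end{cor}

\begin{proof}
Theorem~\ref{thm:Lp} gives (i). Every choice in Section~4 is made from a finite set, so we may always take the lexicographically first admissible one. Then $\Gamma$ is finitely generated and recursively presented. By Higman's theorem \cite{Higman}, it embeds in a finitely presented group, which gives (ii).

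By Proposition~\ref{prop:properties}, the regular representations of suitable finite groups give a trace-preserving embedding of $\vN\Gamma$ into $\mathcal R^\omega$. The conditional expectation makes $L^p(\vN\Gamma)$ a complemented subspace of $L^p(\mathcal R^\omega)$, which gives (iii).
\end{proof}

\section{The uniform approximation property for Schatten classes}

We now apply the same estimates to the finite models. The starting level determines the dimension of the subspace, and the last level is chosen according to the rank.

\begin{thm} \label{thm:schatten}
Let $1\leq p\leq\infty$ with $p\neq2$, and put $\alpha=|1/2-1/p|$. There is a constant $c_p>0$ with the following property. For all $k,r\in\mathbb N$, there are $d\in\mathbb N$ and a subspace $E\subseteq S_p^d$ with $\dim E\leq k$ such that
\[
\|T\|\geq c_p\,k^{\alpha/4}
\]
for every operator $T$ on $S_p^d$ with $T|_E=\mathrm{id}_E$ and $\operatorname{rank}T\leq r$.

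Consequently, $S_p$ fails the UAP for every $p\neq2$.
\end{thm}

\begin{proof}
Put
\[
C_p=1+\frac4{1-2^{-\alpha/4}},\qquad c_p=\frac{2^{-21\alpha/4}}{C_p}.
\]
If $k<2^{21}$, then $c_pk^{\alpha/4}\leq1$, and any one-dimensional subspace will do. Otherwise, choose $m\geq1$ with $2^{m+20}\leq k<2^{m+21}$, and then a finite $N>m$ with
\[
r\,a_N^{-1/2}\leq2^{-m\alpha/4}.
\]
Let $Q$ be a finite $N$-model, as provided by Corollary~\ref{cor:models}, and put $d=|Q|$.

The normalized trace of the $d\times d$ matrices restricts to $\tau$ on $\vN Q$. Hence $Jx=d^{-1/p}x$ defines an isometry $J:L^p(\vN Q)\to S_p^d$. A multiple of the trace-preserving conditional expectation is a contraction $P:S_p^d\to L^p(\vN Q)$ with $PJ=\mathrm{id}$. Put
\[
E=\operatorname{span}\{J\delta_s:s\in\supp\nu_m\}.
\]
By Lemma~\ref{lem:measures}, $\dim E\leq2^{m+20}\leq k$.

Let $T$ be as in the statement, and put $T_0=PTJ$. Then $T_0$ has rank at most $r$ and norm at most $\|T\|$. It fixes $\delta_s$ for each $s\in\supp\nu_m$, so $\beta_m(T_0)=1$. By Lemmas~\ref{lem:extraction}(iii) and~\ref{lem:measures},
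\[
|\beta_N(T_0)|\leq\|\nu_N\|_{\ell^2}\|u_{T_0}\|_{\ell^2}\leq r\,a_N^{-1/2}\|T\|\leq2^{-m\alpha/4}\|T\|.
\]
By \eqref{eq:step}, Lemma~\ref{lem:epsilon} and \eqref{eq:growth},
\[
|\beta_N(T_0)-\beta_m(T_0)|\leq4\|T\|\sum_{n=m}^{N-1}a_n^{-\alpha}\leq\frac{4\cdot2^{-m\alpha/4}}{1-2^{-\alpha/4}}\,\|T\|.
\]
Adding these estimates gives $1\leq C_p2^{-m\alpha/4}\|T\|$. Since $2^m>2^{-21}k$, we conclude that $\|T\|\geq c_pk^{\alpha/4}$.

Finally, suppose that a Banach space $X$ contains a contractively complemented isometric copy of $S_p^d$ for every $d$, as $S_p$ does. If $X$ had the UAP with constant $C$ and rank function $r(\cdot)$, then so would every $S_p^d$, by compression. Choosing $k$ with $c_pk^{\alpha/4}>C$ and taking $r=r(k)$ gives a contradiction.
\end{proof}

A von Neumann algebra is \emph{subhomogeneous} if it is a finite direct sum of matrix algebras over abelian von Neumann algebras. We refer to \cite{PX} for the $L^p$ spaces of general von Neumann algebras.

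\begin{cor} \label{cor:subhomogeneous}
Let $M$ be a von Neumann algebra and let $1\leq p<\infty$ with $p\neq2$. Then $L^p(M)$ has the UAP if and only if $M$ is subhomogeneous.
\end{cor}

\begin{proof}
If $M$ is subhomogeneous, then $L^p(M)$ is isomorphic to a classical $L^p$ space, which has the UAP \cite{PR}.

Otherwise, for every $d$, the algebra $M$ contains $d$ mutually orthogonal equivalent nonzero projections. So it has a corner of the form $M_d(\C)\otimes M_0$ with $M_0\neq0$. The $L^p$ space of this corner is contractively complemented in $L^p(M)$. It contains the contractively complemented isometric copy $S_p^d\otimes h$ of $S_p^d$, where $h$ is a positive unit vector of $L^p(M_0)$. The last paragraph of the preceding proof now applies.
\end{proof}

\begin{rem}
By the Kadec--Snobar theorem, every $k$-dimensional subspace of a Banach space is the range of a projection of norm at most $\sqrt k$. So a power of $k$ is the right order of growth in Theorem~\ref{thm:schatten}. We have not determined the best exponent.
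\end{rem}

\section{The convolver inclusion and invariant uniform Roe algebras}

Let $G$ be a discrete group and let $1<p<\infty$. We use the notation of \cite{Chung}. The algebra $CV_p(G)$ consists of the operators on $\ell^p(G)$ that commute with right translations. The algebras $F_\lambda^p(G)$ and $PM_p(G)$ are the norm closure and the weak$^*$ closure of $\lambda_p(\C G)$. For countable $G$, the invariant uniform Roe algebra $B^p_u(|G|)^G$ also lies between $F^p_\lambda(G)$ and $CV_p(G)$.

We identify $b\in CV_p(G)$ with the function $b\delta_e\in\ell^p(G)$, so that the $(s,t)$ entry of the operator is $b(st^{-1})$. Then these algebras are function spaces in the sense of Section~\ref{sec:function}, and the symbol $u_T$ is the function studied in \cite[Lemma~6.1]{Chung}. The Fig\`a-Talamanca--Herz algebra $A_p(G)$ is a function space as well, and $\|h\|_{A_p(G)^*}=\|\lambda_p(h)\|$ for $h\in\C G$.

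\begin{lem} \label{lem:convolver-norms}
Suppose that $G$ contains a block of size $a$, and put $\gamma=\min\{1/p,1/p'\}$. For every $\chi\in\widehat B$,
\[
\|\lambda_p(\chi f)\|\leq2a^{-\gamma},\qquad
\|\chi\one_H\|_{CV_p(G)^*}\leq1,\qquad
\|\chi\one_H\|_{A_p(G)}\leq1.
\]
\end{lem}

\begin{proof}
Convolution by $\chi f$ has norm at most $2$ on $\ell^1(G)$ and on $\ell^\infty(G)$. By Lemma~\ref{lem:block}, it has norm at most $2a^{-1/2}$ on $\ell^2(G)$. The Riesz--Thorin theorem gives the first estimate.

Let $B^0=B\setminus H$, the subgroup of index two of which $H$ is a coset. Put
\[
\eta=|H|^{-1/p}\chi\one_{B^0}\in\ell^p(G),\qquad
\xi=|H|^{-1/p'}\chi\one_H\in\ell^{p'}(G).
\]
These are unit vectors. Since $\chi$ is real-valued, every $b\in CV_p(G)$ satisfies
\[
\langle b\eta,\xi\rangle=\frac1{|H|}\sum_{s\in H,\ t\in B^0}\chi(st^{-1})\,b(st^{-1})=\sum_{s\in H}\chi(s)b(s).
\]
This proves the second estimate. Taking $b=\lambda_p(s)$ shows that $\chi\one_H$ is the coefficient function $s\mapsto\langle\lambda_p(s)\eta,\xi\rangle$, which proves the third.
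\end{proof}

\begin{thm} (cf.\ \cite[Theorem~6.2]{Chung}) \label{thm:convolver}
Let $G$ be a countable discrete group containing $\Gamma$, and let $1<p<\infty$. Then the inclusion $F_\lambda^p(G)\to CV_p(G)$ is not compactly approximable. Moreover, each of the Banach spaces
\[
F^p_\lambda(G),\qquad B^p_u(|G|)^G,\qquad PM_p(G),\qquad CV_p(G),\qquad A_p(G)
\]
fails the compact approximation property.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:convolver-norms}, both $\varepsilon_n(F_\lambda^p(G),CV_p(G))$ and $\varepsilon_n(A_p(G),A_p(G))$ are at most $2a_n^{-\gamma}$. These bounds are summable by \eqref{eq:growth}. Proposition~\ref{prop:criterion} gives the assertions about the inclusion and about $A_p(G)$. The inclusion factors through each of the other four spaces.
\end{proof}

\begin{rem}
The group $\Gamma$ was built to contain the blocks of Section~3. Our argument does not decide whether $L^p(\vN\,\mathrm{SL}(3,\mathbb Z))$ has the AP for any $p\neq2$.
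\end{rem}

\begin{thebibliography}{99}

\bibitem{Agol} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem{ALR} G.~An, J.-J.~Lee and Z.-J.~Ruan, \emph{On $p$-approximation properties for $p$-operator spaces}, J. Funct. Anal. \textbf{259} (2010), 933--974.

\bibitem{BH} M.~R.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Grundlehren Math. Wiss. 319, Springer, 1999.

\bibitem{BCGNW} J.~Brodzki, S.~J.~Campbell, E.~Guentner, G.~A.~Niblo and N.~J.~Wright, \emph{Property A and $\mathrm{CAT}(0)$ cube complexes}, J. Funct. Anal. \textbf{256} (2009), 1408--1431.

\bibitem{Chung} Y.~C.~Chung, \emph{On some $p$-approximation properties of discrete groups and $\ell^p$ uniform Roe algebras}, arXiv:2606.27230, 2026.

\bibitem{Davie} A.~M.~Davie, \emph{The approximation problem for Banach spaces}, Bull. London Math. Soc. \textbf{5} (1973), 261--266.

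\bibitem{Enflo} P.~Enflo, \emph{A counterexample to the approximation problem in Banach spaces}, Acta Math. \textbf{130} (1973), 309--317.

\bibitem{HK} U.~Haagerup and J.~Kraus, \emph{Approximation properties for group $C^*$-algebras and group von Neumann algebras}, Trans. Amer. Math. Soc. \textbf{344} (1994), 667--699.

\bibitem{HW} F.~Haglund and D.~T.~Wise, \emph{Special cube complexes}, Geom. Funct. Anal. \textbf{17} (2008), 1551--1620.

\bibitem{Higman} G.~Higman, \emph{Subgroups of finitely presented groups}, Proc. Roy. Soc. London Ser. A \textbf{262} (1961), 455--475.

\bibitem{JR} M.~Junge and Z.-J.~Ruan, \emph{Approximation properties for noncommutative $L_p$-spaces associated with discrete groups}, Duke Math. J. \textbf{117} (2003), 313--341.

\bibitem{dLdlS} T.~de Laat and M.~de la Salle, \emph{Approximation properties for noncommutative $L^p$-spaces of high rank lattices and nonembeddability of expanders}, J. Reine Angew. Math. \textbf{737} (2018), 49--69.

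\bibitem{Laf} V.~Lafforgue, \emph{Un renforcement de la propri\'et\'e (T)}, Duke Math. J. \textbf{143} (2008), 559--602.

\bibitem{LdlS} V.~Lafforgue and M.~de la Salle, \emph{Noncommutative $L^p$-spaces without the completely bounded approximation property}, Duke Math. J. \textbf{160} (2011), 71--116.

\bibitem{PR} A.~Pe{\l}czy\'nski and H.~P.~Rosenthal, \emph{Localization techniques in $L^p$ spaces}, Studia Math. \textbf{52} (1975), 263--289.

\bibitem{PX} G.~Pisier and Q.~Xu, \emph{Non-commutative $L^p$-spaces}, Handbook of the geometry of Banach spaces, Vol.~2, North-Holland, 2003, 1459--1517.

\bibitem{Sz78} A.~Szankowski, \emph{Subspaces without the approximation property}, Israel J. Math. \textbf{30} (1978), 123--129.

\bibitem{Sz81} A.~Szankowski, \emph{$B(\mathcal H)$ does not have the approximation property}, Acta Math. \textbf{147} (1981), 89--108.

\bibitem{Sz84} A.~Szankowski, \emph{On the uniform approximation property in Banach spaces}, Israel J. Math. \textbf{49} (1984), 343--359.

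\end{thebibliography}
\end{document}
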